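\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem*{thm}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tw}{Tw}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Simple modules of rational Cherednik algebras for finite Coxeter groups at $t=0$}
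\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that symplectic reflection algebras at $t=0$ are locally Koszul. From this we obtain the $W$-characters of all simple modules of the rational Cherednik algebra at $t=0$ of a finite Coxeter group $W$, for all parameters, and the graded characters of the cuspidal ones.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{} The simple modules of a rational Cherednik algebra $H_c$ at $t=0$ are finite dimensional. Their characters have been sought since the work of Etingof--Ginzburg \cite{EG} and Gordon \cite{G1}; see \cite{T2} for a survey. Most progress has concerned a coarser invariant, the blocks of the restricted algebra, which Martino determined for $G(m,d,n)$ at all parameters in \cite{M}. Over a smooth point of the centre the simple module affords the regular representation, and Bellamy \cite{B} reduced the general case to \emph{cuspidal} modules, those lying over a zero-dimensional symplectic leaf. In this paper we compute the characters of the cuspidal modules for every finite Coxeter group. The answer is a recursion of Kazhdan--Lusztig type in the character ring, and the proof does not use the classification.

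\subsection{}\label{recursion} Let $W$ be a finite Coxeter group of rank $n$, with reflection representation $\h$ and set of reflections $\cS$. Let $c$ be a real parameter; complex parameters are reduced to real ones in \ref{complex}. Write $\Omega_E$ for the scalar by which $\Omega=\frac12\sum_{s\in\cS}c_ss$ acts on $E\in\Irr W$.

Let $R(W)$ be the character ring. Call the basis element $u^mE$ of $R(W)[u^{\pm1}]$ \emph{positive} or \emph{negative} if $(\Omega_E,m)$ is greater or smaller than $(0,0)$ in the lexicographic order. Let $[f]_{>0}$ be the sum of the terms of $f$ involving positive basis elements, and put $[f]_{\leq0}=f-[f]_{>0}$. For $E$ with $\Omega_E=0$ define $\chi_E(z,u)=\sum_{k\geq0}\chi_kz^k$ by $\chi_0=E$ and
\begin{equation}\label{rec}
\chi_k=\sum_{i=1}^{\min(k,n)}(-1)^{i-1}\Big(\big[u^{i}\,\Lambda^i\h\cdot\chi_{k-i}\big]_{\leq0}+\big[u^{-i}\,\Lambda^i\h\cdot\chi_{k-i}\big]_{>0}\Big).
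\end{equation}
Put $\lambda(z)=\sum_i(-z)^i\Lambda^i\h$. By construction, $\chi_E\lambda(zu)-E$ involves only positive basis elements. Let $\cF_c(W)$ be the largest subset of $\{E:\Omega_E=0\}$ each of whose members $E$ satisfies:
\begin{itemize}
\item[(F1)] $\chi_E$ is a polynomial in $z$ of degree at most $|\cS|$;
\item[(F2)] $\chi_E\lambda(z/u)-E$ involves only negative basis elements;
\item[(F3)] every $E'$ with $\Omega_{E'}=0$ which occurs in $\chi_E\lambda(zu)$ or in $\chi_E\lambda(z/u)$ lies in the subset.
\end{itemize}
This set is determined by $|\cS|+n$ steps of (\ref{rec}).

\subsection{}\label{main} The group $\SL_2$ acts on $H_c$, and it fixes the central character of every cuspidal module. Let $L_c(E)$ be the simple head of the baby Verma module attached to $E$. Our main result is the following.

\begin{thm}
Let $W$ be a finite Coxeter group and let $c$ be real.
\begin{itemize}
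\item[(a)] The central character of $L_c(E)$ is fixed by $\SL_2$ if and only if $E\in\cF_c(W)$. In this case the graded $W$-character of $L_c(E)$ is $\chi_E(z,1)$.
\item[(b)] The $W$-characters of the simple $H_c$-modules are exactly the characters $\Ind_{W'}^W\chi_{E}(1,1)$, where $W'$ is a parabolic subgroup of $W$ and $E\in\cF_c(W')$.
\end{itemize}
\end{thm}

For $E\in\cF_c(W)$ the recursion also gives the graded decomposition numbers of baby Verma modules and the Ext groups from Verma modules to $L_c(E)$, see \ref{proofmain}.

\subsection{} The proof rests on a structure theorem which holds for every finite symplectic group and every parameter: the completion of a symplectic reflection algebra at $t=0$ at any point of its centre is Morita equivalent to a completed Koszul algebra $A$ (Theorem \ref{koszul}). We obtain this from Hermitian metrics on simple modules which satisfy K\"ahler identities.

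The same metrics give $L_c(E)$ a second grading, recorded by $u$. The recursion follows once we know that this grading is trivial on Koszul cohomology, Theorem \ref{purity}. This is false for general blocks, already in type $A$. At an $\SL_2$-fixed point we prove it by letting $u$ act on the centre of $A$. A nontrivial action would produce an equilibrium of the Calogero--Moser flow which is not invariant under time reversal, and Proposition \ref{equilibria} shows that there are none.

\subsection{Relation to earlier work and further questions}
Characters at singular points were known for dihedral groups, see \cite{T2}, and by computer for some small groups including $H_3$, \cite{T1}. Modules which remain irreducible over $W$ were studied in \cite{BT} and \cite{C2}. Bonnaf\'e and Rouquier \cite{BR} proved that the decomposition matrix of a block has rank one. We know of no earlier character formula covering $F_4$, $H_4$, $E_6$, $E_7$ or $E_8$.

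Several of our ideas have models elsewhere. Section \ref{harmonic} is a finite-dimensional analogue of the theories of harmonic and hyperholomorphic bundles, \cite{S} and \cite{V}, and uses the formality argument of \cite{DGMS}. Hyperk\"ahler rotation was applied to $G(m,1,n)$ by Gordon \cite{G2}. The identity (\ref{dirac}) is Ciubotaru's formula for the square of the Dirac operator \cite{C1}, and Proposition \ref{triangular}(a) has the shape of the triangularity of Macdonald polynomials \cite{H}. Theorem \ref{koszul} parallels the Koszulity of the noncommutative Springer resolution \cite{BM}. It implies that Calogero--Moser singularities are formally conical, which is now known for all symplectic singularities \cite{XZG}. In type $A$ the equilibria of \ref{equilibria} are classical, see \cite{AMM} and \cite{DG}.

Two problems are not solved here. For $E\notin\cF_c(W)$ we determine neither the grading on $L_c(E)$ nor which character of Theorem \ref{main}(b) it affords. For non-real reflection groups Theorem \ref{koszul} holds, but there is in general no action of $\SL_2$ and we have no character formula.

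\section{Rational Cherednik algebras}

\subsection{Symplectic reflection algebras}\label{sra}
Let $(V,\omega)$ be a complex symplectic vector space and $G\subset\mathrm{Sp}(V)$ a finite group. Let $\cS$ be the set of $s\in G$ with $\operatorname{rk}(1-s)=2$, and let $\omega_s$ be the form with radical $V^s$ which agrees with $\omega$ on $(1-s)V$. For a conjugation invariant function $c:\cS\to\C$ put
\[\kappa=-\sum_{s\in\cS}c_s\,\omega_s\otimes s,\qquad H_c=T(V)\rtimes G\,\big/\,\big([v,w]-\kappa(v,w)\big).\]
Let $Z_c$ be the centre of $H_c$, let $X_c=\operatorname{Spec}Z_c$, and let $e\in\C G$ be the symmetriser. We use the following results of \cite{EG}: $\operatorname{gr}H_c=S(V)\rtimes G$; the algebra $H_c$ is finite over the finitely generated normal domain $Z_c\cong eH_ce$; and $H_c=\End_{Z_c}(H_ce)$.

For a closed point $p\in X_c$ let $\widehat H_p$ be the completion of $H_c$ at $p$. Its centre is the completion $\widehat Z_p$ of $Z_c$, a local domain. Let $\cC_p$ be the category of finite-dimensional $\widehat H_p$-modules. By the Artin--Rees lemma, the injective hull over $H_c$ of an object of $\cC_p$ is a union of objects of $\cC_p$.

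\subsection{Coxeter groups}\label{coxeter}
For $G=W$ we take $V=\h\otimes\C^2$. A real orthonormal basis of $\h$ gives a basis $x_i,y_i$ of $V$ with $\omega(y_i,x_j)=\delta_{ij}$. Let $\alpha_s=(\alpha_{s,i})_i$ be a unit root of $s$, and put $\alpha_s(x)=\sum_i\alpha_{s,i}x_i$. The relations become
\[[x_i,x_j]=[y_i,y_j]=0,\qquad [y_i,x_j]=-\sum_{s\in\cS}c_s\alpha_{s,i}\alpha_{s,j}\,s.\]
We grade $H_c$ by $\deg x_i=1$ and $\deg y_i=-1$. The centre contains $\C[x]^W$, $\C[y]^W$ and the Euler element
\[\mathbf{eu}=\tfrac12\sum_i(x_iy_i+y_ix_i)=\sum_ix_iy_i-\Omega.\]

The Verma module is $\Delta(E)=H_c\otimes_{\C[y]\rtimes W}E$, and the baby Verma module is $\overline\Delta(E)=\Delta(E)/\C[x]^W_+\Delta(E)$. We recall some facts from \cite{G1}. The head $L(E)=L_c(E)$ of $\overline\Delta(E)$ is simple and lives in degrees between $0$ and $|\cS|$. Its lowest piece is $E$, and this is the common kernel of the $y_i$. Every graded simple module is a shift of some $L(E)$. The blocks correspond to the $\C^*$-fixed points $p\in X_c$. We write $F_p\subset\Irr W$ for the block of $p$, so that the $L(E)$ with $E\in F_p$ are the simple objects of $\cC_p$. The element $\mathbf{eu}$ acts on $L(E)$ by $-\Omega_E$.

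The Koszul resolution gives, for every module $N$,
\begin{equation}\label{ext}
\Ext^i_{H_c}(\Delta(E),N)=\Hom_W(E,H^i(y;N)),
\end{equation}
where $H^*(y;N)$ is the Koszul cohomology of the operators $y_i$. Central elements of degree zero act on $\Delta(E)$ by scalars and separate the $\C^*$-fixed points. So (\ref{ext}) vanishes for $N=L(E')$ unless $E$ and $E'$ lie in the same block.

\subsection{Symmetries}\label{symmetries}
The action of $\SL_2$ on $\C^2$ induces an action on $H_c$, whose diagonal torus gives the grading. The root vectors act by derivations $\partial,\partial'$ which kill $W$ and satisfy
\[\partial x_i=y_i,\quad\partial y_i=0,\qquad\partial'x_i=0,\quad\partial'y_i=x_i.\]
We also need the \emph{time reversal} automorphism
\[\sigma:\ x_i\mapsto x_i,\quad y_i\mapsto-y_i,\quad w\mapsto\sgn(w)w.\]
The twist of $L(E)$ by $\sigma$ is $L(E\otimes\sgn)$.

\begin{lem}
Let $p\in X_c$ be fixed by $\SL_2$ and let $E\in F_p$. Then $\Omega_E=0$, the highest piece of $L(E)$ is isomorphic to $E$, and $\sigma(p)=p$.
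\end{lem}
\begin{proof}
The element $2\,\mathbf{eu}=\partial(\sum_ix_i^2)$ vanishes at $p$, so $\Omega_E=0$. Being connected, $\SL_2$ preserves the isomorphism class of each of the finitely many simple objects of $\cC_p$. An intertwiner for the element $x_i\mapsto y_i$, $y_i\mapsto-x_i$ maps the lowest piece of $L(E)$ onto the highest. Hence $H^n(y;L(E))$ contains $E\otimes\sgn$, and $E\otimes\sgn\in F_p$ by (\ref{ext}).
\end{proof}

\subsection{Parabolic subgroups}\label{parabolic}
Let $\xi\in\h$ have stabiliser $W'$, and write $\h=\h'\oplus\h^{W'}$. The Cherednik algebra $H_c(W',\h)$ is the tensor product of $H_c(W')=H_c(W',\h')$ with a polynomial ring in central variables $x'',y''$. We use two results.

(i) (\cite{BE}; see \cite{B} for $t=0$.) The completion of $H_c$ at the orbit $W\xi$ in the variables $x$ is a matrix algebra over the completion of $H_c(W',\h)$ at $\xi$. The resulting equivalence sends a finite-dimensional module $M$ to $\pi M$, where $\pi$ is the projection to the generalised $\xi$-eigenspace of $x$. Here $y_i$ acts on $\pi M$ by $\pi y_i\pi$, and $M\cong\Ind_{W'}^W\pi M$ as $W$-modules.

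(ii) (\cite{B}.) Every simple $H_c$-module is isomorphic as a $W$-module to $\Ind_{W'}^WL$, for some parabolic subgroup $W'$ and some cuspidal simple $H_c(W')$-module $L$.

There are finitely many zero-dimensional leaves, so each is fixed by $\SL_2$.

\section{Harmonic metrics and Koszul algebras}\label{harmonic}

In this section $G$ and $c$ are arbitrary, as in \ref{sra}. Brackets denote graded commutators.

\subsection{}\label{setup}
Choose an antilinear $G$-equivariant map $J:V\to V$ with $J^2=-1$ such that $\omega(v,Jw)$ is a positive definite Hermitian form. Let $(v_i)$ be an orthonormal basis; then so is $(Jv_i)$.

Let $M$ be a finite-dimensional $H_c$-module with a $G$-invariant Hermitian metric. Write $a(v)$ for the action of $v\in V$ and put $b(v)=a(Jv)^*$, so that $b(Jv)^*=-a(v)$. We regard $a$ and $b$ as elements of degree one in the graded algebra
\[C(M)=(\Lambda V^*\otimes\End M)^G.\]
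The relations of $H_c$ and their adjoints read
\[a^2=\kappa,\qquad b^2=-\kappa^\dagger,\qquad\text{where }\kappa^\dagger=-\sum_s\overline{c_s}\,\omega_s\otimes s^{-1}.\]
Since $\omega_s\wedge s\eta=\omega_s\wedge\eta$ for all $\eta\in\Lambda V^*$, both $\kappa$ and $\kappa^\dagger$ are central in $C(M)$.

Put $a_i=a(v_i)$ and
\begin{equation}\label{mu}
\mu=\sum_i[a_i,a_i^*]=-\frac12\sum_i(ab+ba)(v_i,Jv_i).
\end{equation}
We call the metric \emph{harmonic} if $\mu=0$. Write $\|f\|^2=\tr ff^*$. If $\pi$ is the orthogonal projection onto a submodule, then
\begin{equation}\label{sub}
\tr(\pi\mu)=\sum_i\|\pi a_i(1-\pi)\|^2.
\end{equation}
So a submodule on which $\mu$ has trace zero is stable under $b$.

\subsection{}\label{flat} The equation $\mu=0$ implies a much stronger one.

\begin{prop}
Every finite-dimensional semisimple $H_c$-module has a harmonic metric. For any harmonic metric we have $ab+ba=0$.
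\end{prop}
\begin{proof}
If $M$ is semisimple, the orbit of $a$ under $\operatorname{Aut}_G(M)$ is closed, and $\mu$ vanishes at a point of minimal norm on it, \cite{K}. This gives the first claim.

Put $a_i'=a(Jv_i)$, $b_i=b(v_i)$ and $\theta=\sum_i[a_i,a_i']$. The value of $ab+ba$ on $(v_i,v_j)$ is $[a_i,b_j]-[a_j,b_i]$. We first show that
\begin{equation}\label{energy}
\sum_{i,j}\|[a_i,b_j]-[a_j,b_i]\|^2=2\|\mu\|^2+2\sum_{i,j}\|[a_i,a_j]\|^2-\|\theta\|^2.
\end{equation}
The left side equals $2\sum\|[a_i,a_j^*]\|^2-2Y$, where $Y=\sum\tr([a_i,b_j][a_i',a_j^*])$. Expanding traces gives
\[\|[f,g^*]\|^2=\|[f,g]\|^2+\tr([f,f^*][g,g^*]),\]
which accounts for the first two terms on the right of (\ref{energy}). By the Jacobi identity,
\[Y+\sum_{i,j}\tr([b_j,a_i'][a_i,a_j^*])+\sum_{i,j}\tr([a_i',a_i][b_j,a_j^*])=0.\]
The tensor $\sum_iv_i\otimes Jv_i$ is antisymmetric, so the first sum equals $Y$. The second equals $-\|\theta\|^2$. This proves (\ref{energy}).

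Now fix $s\in\cS$. Choose the orthonormal basis so that $v_1$ and $v_2=Jv_1$ span $(1-s)V$, and put $\tau_s=\tr([a_1,a_2]s^{-1})$. For $i>2$ the operator $a_i$ commutes with $s$, so $\tr([a_i,a_i']s^{-1})=0$. Hence
\[\tr(\theta s^{-1})=2\tau_s=\sum_{i,j}\overline{\omega_s(v_i,v_j)}\,\tr([a_i,a_j]s^{-1}),\]
and the outer expressions do not depend on the basis. We have $\theta=-2\sum_sc_ss$ and $[a_i,a_j]=\kappa(v_i,v_j)$. Multiplying by $-2\overline{c_s}$ and summing over $s$ therefore gives $\|\theta\|^2=2\sum\|[a_i,a_j]\|^2$. So (\ref{energy}) vanishes when $\mu=0$.
\end{proof}

\subsection{K\"ahler identities}\label{kaehler}
Suppose that a finite-dimensional graded Hermitian space $C$ carries anticommuting differentials $d,d'$ with
\begin{equation}\label{KI}
[d,d'^*]=0,\qquad[d,d^*]=[d',d'^*]=:\square.
\end{equation}
On an eigenspace of $\square$ with nonzero eigenvalue, $d$, $d'$ and their adjoints satisfy the relations of a Clifford algebra. Such an eigenspace is therefore free over the exterior algebra on $d,d'$. It follows that $\ker\square$ maps isomorphically to $(\ker d\cap\ker d')/\im dd'$, and to the cohomology of every nonzero linear combination of $d$ and $d'$. It also follows, as in \cite{DGMS}, that
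\begin{equation}\label{roof}
(C,d)\longleftarrow(\ker d',d)\longrightarrow(\ker d'/\im d',0)
\end{equation}
are quasi-isomorphisms.

\begin{lem}
For a harmonic metric, $d=[a,\cdot\,]$ and $d'=[b,\cdot\,]$ are anticommuting differentials on $C(M)$ satisfying (\ref{KI}). Every homomorphism between modules with harmonic metrics commutes with $b$. An isomorphism between two such simple modules is a multiple of an isometry.
\end{lem}
\begin{proof}
We have $d^2=d'^2=0$ because $\kappa$ and $\kappa^\dagger$ are central, and $[d,d']=0$ by Proposition \ref{flat}. Let $\ell$ be multiplication by $\omega$. We have $d^*=\sum_i\iota(v_i)\operatorname{ad}a_i^*$, where $\iota$ denotes contraction, and $b_j=\sum_i\omega(v_j,v_i)a_i^*$. Thus $[\ell,d^*]=d'$, and in the same way $[\ell,d'^*]=-d$. Applying $[\ell,\cdot\,]$ to $(d^*)^2=0$ and to $[d^*,d'^*]=0$ gives (\ref{KI}).

In degree zero, $d$ and $d'$ both have kernel $\ker\square$. Applied to a direct sum, this shows that a homomorphism $T$ commutes with $b$. Then $T^*$ is a homomorphism, and Schur's lemma applies to $T^*T$.
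\end{proof}

\subsection{A Koszul theorem}\label{koszul}
Let $p\in X_c$, let $L_1,\dots,L_r$ be the simple objects of $\cC_p$, and let $M=\bigoplus_iL_i$ with a harmonic metric. Let $1_i$ be the projection to $L_i$, and let $B$ be the graded algebra $\ker d'/\im d'$ formed from $C(M)$. Define $A$ to be the path algebra of the quiver whose arrows from $j$ to $i$ form a basis of $(1_iB^11_j)^*$, modulo the quadratic relations dual to the product $B^1\otimes_{B^0}B^1\to B^2$. Put $\widehat A=\prod_jA_j$.

\begin{thm}
The algebra $A$ is Koszul, and $\widehat H_p$ is Morita equivalent to $\widehat A$.
\end{thm}
\begin{proof}
Let $R$ be a differential graded algebra in nonnegative degrees containing the idempotents $1_i$. An object of the category $\Tw(R)$ is a finite-dimensional space $U=\bigoplus_iU_i$ together with an element
\[\alpha\in\bigoplus_{i,j}1_iR^11_j\otimes\Hom(U_j,U_i),\qquad d\alpha+\alpha^2=0,\]
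which is strictly triangular for some flag in $U$ compatible with the decomposition. To two objects we attach the complex $\bigoplus1_iR1_j\otimes\Hom(U_j,U_i')$ with differential $f\mapsto df+\alpha'f-(-1)^{\deg f}f\alpha$. The morphisms are its cocycles of degree zero.

A quasi-isomorphism $R\to R'$ induces quasi-isomorphisms of these complexes, as one sees by filtering them with the flags. Objects are iterated extensions, classified by first cohomology groups, so $\Tw(R)\to\Tw(R')$ is an equivalence; compare \cite[\S3]{S}. The maps (\ref{roof}) are algebra homomorphisms, and we get
\begin{equation}\label{equiv}
\Tw(C(M))\simeq\Tw(B).
\end{equation}

By definition, $\Tw(B)$ is the category of finite-dimensional nilpotent $A$-modules. On the other side, $d\alpha+\alpha^2=0$ says that $a+\alpha$ makes $\bigoplus L_i\otimes U_i$ an $H_c$-module. Composition series split over $G$, so $\Tw(C(M))\simeq\cC_p$. This gives the Morita equivalence.

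Any $N\in\cC_p$ has the projective resolution $H_c\otimes_{\C G}(\Lambda V\otimes N)$. Its differential is the Koszul differential for the difference of the actions of $V$ on $H_c$ and on $N$. This squares to zero for the reason that made $\kappa$ central, and exactness is seen on the associated graded. Hence the complexes attached to pairs of objects of $\Tw(C(M))$ compute $\Ext_{H_c}$.

The graded dual $A^\vee=\bigoplus_jA_j^*$ is the injective hull of $A_0$ among locally nilpotent $A$-modules. By \ref{sra} it corresponds to an injective $H_c$-module. Passing to the limit over its finite-dimensional submodules, we find that the complex $B\otimes_{B^0}A^\vee$ has cohomology $B^0$, in degree zero. Its graded dual is a projective resolution of $A_0$ whose $i$th term $A\otimes_{A_0}(B^i)^*$ is generated in degree $i$. So $A$ is Koszul.
\end{proof}

Taking centres in (\ref{equiv}) identifies $\widehat Z_p$ with $\prod_jZ(A)_j$. In particular $Z(A)$ is a finitely generated graded domain with $Z(A)_0=\C$, and the quiver of $A$ is connected.

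\section{A second grading}

We return to Coxeter groups. Until \ref{complex} the parameter $c$ is real, so that $\kappa^\dagger=\kappa$.

\subsection{}\label{second}
Take $Jy_i=x_i$ and $Jx_i=-y_i$, so that $b(y_i)=x_i^*$ and $b(x_i)=-y_i^*$. The group $\SU_2\subset\SL_2$ commutes with $J$, and $\sigma$ anticommutes with it. Both act unitarily on $V$, so twisting by them preserves harmonic metrics. Let $\gamma\in\SU_2\cup\{\sigma\}$, and let $T$ be an invertible operator on a module with harmonic metric such that $ThT^{-1}=\gamma(h)$ for $h\in H_c$. By Lemma \ref{kaehler},
\begin{equation}\label{twist}
Tb(v)T^{-1}=\begin{cases}b(\gamma v)&\text{if }\gamma\in\SU_2,\\-b(\gamma v)&\text{if }\gamma=\sigma.\end{cases}
\end{equation}
The same lemma, applied to the diagonal torus of $\SU_2$, shows that the graded pieces of $L(E)$ are orthogonal.

\begin{lem}
There is a unitary action $\zeta\mapsto g_\zeta$ of the unit circle on $L(E)$ which commutes with $W$, preserves the grading, is trivial on the lowest piece, and satisfies
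\[g_\zeta(a\pm b)g_\zeta^{-1}=\zeta^{\pm1}(a\pm b).\]
Its weights in degree $k$ are congruent to $k$ modulo $2$.
\end{lem}
\begin{proof}
For $\zeta=e^{i\phi}$ put $a_\zeta=a\cos\phi+ib\sin\phi$. The corresponding adjoint element is $b_\zeta=b\cos\phi+ia\sin\phi$. By Proposition \ref{flat}, $a_\zeta^2=\kappa$ and $a_\zeta b_\zeta+b_\zeta a_\zeta=0$. So $a_\zeta$ is another graded $H_c$-module structure, and the metric is harmonic for it by (\ref{mu}). By (\ref{sub}) a submodule is stable under $b_\zeta$, hence under $a$. The new module is thus simple with lowest piece $E$.

Let $g_\zeta$ be the isomorphism from $L(E)$ to the new module which is the identity on $E$. By Lemma \ref{kaehler} it is unitary and conjugates $a\pm b$ to $a_\zeta\pm b_\zeta=\zeta^{\pm1}(a\pm b)$. The piece of degree $k$ is spanned by products of $k$ operators $(a\pm b)(x_i)$ applied to $E$. This gives the group law and the last claim.
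\end{proof}

We call the weight of $g_\zeta$ the \emph{$u$-weight}. We write $\ch$ for characters in which $z$ records the degree and $u$ the $u$-weight.

\subsection{Koszul cohomology}\label{triangular}
Let $L=L(E)$. Let $\epsilon_i$ and $\iota_i=\epsilon_i^*$ be the operators of exterior multiplication and contraction on $\Lambda\h$. On $\Lambda\h\otimes L$, with the diagonal action of $W$, put
\[d=\sum_i\epsilon_iy_i,\qquad d'=\sum_i\epsilon_ix_i^*.\]
These are the multiplications by $a$ and $b$ restricted to the span of the $y_i$, so they are anticommuting differentials. The cohomology of $d$ is $H^*(y;L)$. Put $\square=[d,d^*]$ and $\cH(L)=\ker\square\cong H^*(y;L)$.

\begin{prop}
The space $\cH(L)$ is stable under $g_\zeta$. Put
\[P_{E,E'}(z,u,v)=\sum_i(-zv)^i\ch\Hom_W(E',\cH^i(L(E))),\]
where $\ch$ refers to the two gradings of the factor $L$.
\begin{itemize}
\item[(a)] If $\Omega_{E'}<\Omega_E$, then $E'$ does not occur in $\ch L\cdot\lambda(zu)$. If $\Omega_{E'}>\Omega_E$, then $E'$ does not occur in $\ch L\cdot\lambda(z/u)$.
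\item[(b)] If $\Omega_{E'}=\Omega_E$, then (\ref{KI}) holds on the $E'$-isotypic part of $\Lambda\h\otimes L$, and the coefficient of $E'$ in $\ch L\cdot\lambda(zu^{\pm1})$ is $P_{E,E'}(z,u,u^{\pm1})$.
\end{itemize}
\end{prop}
\begin{proof}
A reflection $s$ acts on $\Lambda\h$ by $1-2\sum_{i,j}\alpha_{s,i}\alpha_{s,j}\epsilon_i\iota_j$. Therefore
\begin{equation}\label{dirac}
[d,d'^*]=\sum_ix_iy_i+\sum_{i,j}\epsilon_i\iota_j[y_i,x_j]=\mathbf{eu}+\Omega,
\end{equation}
with $\Omega$ acting diagonally. On the $E'$-isotypic part this is the real number $\delta=\Omega_{E'}-\Omega_E$.

Evaluating $ab+ba=0$ on $(y_i,x_j)$ gives $[y_i,y_j^*]=[x_i^*,x_j]$. Hence
\[[d,d^*]-[d',d'^*]=1\otimes Q,\qquad Q=\sum_i(y_i^*y_i-x_ix_i^*).\]
By (\ref{dirac}) and the Jacobi identity, the left side commutes with $d$ and $d'$. So the self-adjoint operator $Q$ commutes with the $y_i$, the $x_i$ and $W$. It kills the lowest piece of $L$, whence $Q=0$.

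Thus $d\pm d'$ has Laplacian $2(\square\pm\delta)$. Since $g_\zeta$ is unitary and rescales $d\pm d'$ by $\zeta^{\pm1}$, it commutes with $\square$. The differential $d\mp d'$ preserves both gradings if $\Lambda^i\h$ is given weight $(zu^{\pm1})^i$, and its Euler characteristic is then $\ch L\cdot\lambda(zu^{\pm1})$. If $\delta<0$ then $d-d'$ is acyclic, and if $\delta>0$ then $d+d'$ is acyclic. If $\delta=0$, both have cohomology $\ker\square$.
\end{proof}

\subsection{Verma modules}\label{verma}
Let $p$ be a $\C^*$-fixed point and keep the notation of \ref{koszul}, with the idempotents now indexed by $F_p$. For $E\in F_p$ put $\cH_E=\Hom_W(E,\cH(M))$.

Restriction of forms makes $\Hom_W(E,\Lambda\h\otimes M)$ a module over $C(M)$, compatibly with both differentials. So $\cH_E$ is a graded $B$-module. Both $B$ and $\cH_E$ have the form $(\ker d\cap\ker d')/\im dd'$. Hence $g_\zeta$ acts on $B$ and $A$ by algebra automorphisms, and compatibly on $\cH_E$.

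\begin{lem}
If $N\in\cC_p$ corresponds to $(U,\alpha)\in\Tw(B)$, then the complex $\cH_E\otimes_{B^0}U$ with differential $\alpha$ computes $\Ext_{H_c}(\Delta(E),N)$. Moreover $\cH_E^{i+1}=B^1\cH_E^i$ for all $i\geq0$.
\end{lem}
\begin{proof}
By Proposition \ref{triangular}(b), the maps (\ref{roof}) for $\Hom_W(E,\Lambda\h\otimes M)$ are quasi-isomorphisms of modules over the algebra $\ker d'\subset C(M)$. Twisting by an object of $\Tw(\ker d')$ and filtering by its flag gives the first claim, by (\ref{ext}).

Now let $U$ increase to the injective module $A^\vee$. The complex becomes exact in positive degrees, and its differential maps $\cH^i_E\otimes A_j^*$ to $\cH_E^{i+1}\otimes A_{j-1}^*$. Exactness at $\cH_E^{i+1}\otimes A_0^*$ is the second claim.
\end{proof}

\subsection{A purity theorem}\label{purity} The next result is the main step towards Theorem \ref{main}. We prove it in Section \ref{proofpurity}.

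\begin{thm}
Let $p\in X_c$ be fixed by $\SL_2$. Then $g_\zeta$ acts trivially on $\cH(L(E))$ for all $E\in F_p$.
\end{thm}

\section{Proof of Theorem \ref{purity}}\label{proofpurity}

\subsection{Equilibria}\label{equilibria}
The derivation $\partial$ generates the Calogero--Moser flow on $X_c$. To study its fixed points we allow an external potential. For $f\in\C[x]^W$ let $\partial_f$ be the derivation of $H_c$ which kills $W$ and the $x_i$, and sends $y_i$ to the partial derivative $f_i$. It is well defined because
\[[y_i,f_j]=-\sum_{s}c_s\alpha_{s,i}\alpha_{s,j}\frac{\sum_k\alpha_{s,k}f_k}{\alpha_s(x)}\,s\]
is symmetric in $i$ and $j$. It commutes with $\partial'$, and its homogeneous components have positive degree.

\begin{lem}
Let $L$ be a simple module on which the $x_i$ are nilpotent, with central character $\psi$. If $\psi\circ(\partial+\partial_f)=0$ on $Z_c$, then $\psi$ is fixed by $\SL_2$.
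\end{lem}
\begin{proof}
Write $Z_c=\bigoplus_kZ_k$. Some nonzero vector of $L$ is killed by all $x_i$, so $\psi(Z_k)=0$ for $k>0$ by the PBW theorem. Let $\psi_0$ be the linear form equal to $\psi$ on $Z_0$ and zero in other degrees. For $h\in Z_2$ we have $\psi_0(\partial h)=-\psi(\partial_fh)=0$. So $\psi_0$ has weight zero and is killed by $\partial$, and it is therefore $\SL_2$-invariant.

We show by induction on $j\geq1$ that $\psi(Z_{-j})=0$. By the representation theory of $\mathfrak{sl}_2$, every element of $Z_{-j}$ has the form $\partial\partial'h$ with $h\in Z_{-j}$. Then
\[\psi(\partial\partial'h)=-\psi(\partial'\partial_fh).\]
All components of $\partial'\partial_fh$ have degree greater than $-j$, so on the right we may replace $\psi$ by $\psi_0$. This gives zero. Thus $\psi=\psi_0$.
\end{proof}

\begin{prop}
Every point of $X_c$ at which $\partial Z_c$ vanishes is fixed by $\sigma$.
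\end{prop}
\begin{proof}
Let $L$ be a simple module over such a point. The connected group $\exp(\C\partial)$ preserves the annihilator of $L$. Derivations of $\End L$ are inner, so there is an operator $D$ commuting with $W$ such that
\[[D,x_i]=y_i,\qquad[D,y_i]=0.\]

Let $\xi$ be an eigenvalue of $x$ on $L$ and use the notation of \ref{parabolic}. An operator between two distinct generalised eigenspaces of $x$ is determined by its commutators with the $x_j$. Hence the only off-diagonal components of $y_i$ and $D$ entering or leaving $\pi L$ connect it with the spaces $s\pi L$ for $s\in\cS\setminus W'$, which are pairwise distinct. These components are
\[\frac{c_s\alpha_{s,i}}{2\alpha_s(x)}\,s\qquad\text{and}\qquad-\frac{c_s}{4\alpha_s(x)^2}\,s,\]
respectively. Put $D'=\pi D\pi$ and $y_i'=\pi y_i\pi$. The diagonal parts of the equations for $D$ are then
\[[D',x_i]=y_i',\qquad[D',y_i']=f_i(x),\qquad\text{where }f=\sum_{s\in\cS\setminus W'}\frac{c_s^2}{8\alpha_s(x)^2}.\]

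The module $\pi L$ is simple, so $x''$ acts on it by scalars and $y''=[D',x'']$ acts by zero. The remaining $x_i$ are nilpotent, so we may replace $f$ by a $W'$-invariant Taylor polynomial on $\h'$. Then $D'$ implements the derivation $\partial+\partial_f$ of $H_c(W')$. By the lemma above, the central character of $\pi L$ is fixed by $\SL_2$, and by Lemma \ref{symmetries} it is fixed by $\sigma$. The equivalence of \ref{parabolic}(i) commutes with twisting by $\sigma$ and identifies the completed centres. So $L$ and its twist by $\sigma$ have the same central character.
\end{proof}

\subsection{The action on the centre}\label{centre}
For the rest of this section $p$ is fixed by $\SL_2$. By Lemma \ref{symmetries}, for each $\gamma\in\SU_2\cup\{\sigma\}$ there is an operator $T_\gamma$ on $M$ with $T_\gamma hT_\gamma^{-1}=\gamma(h)$. By (\ref{twist}) and Schur's lemma,
\begin{equation}\label{commute}
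T_\gamma g_\zeta T_\gamma^{-1}=g_\zeta\quad(\gamma\in\SU_2),\qquad T_\sigma g_\zeta T_\sigma^{-1}\in g_\zeta^{-1}(B^0)^\times.
\end{equation}
Indeed, in the first case the two actions on each $L(E)$ differ by a character. They have the same finite set of weights, so this character is trivial.

The automorphism $f\mapsto T_\gamma f(\gamma^{-1}\cdot)T_\gamma^{-1}$ of $C(M)$ fixes $a$ and sends $b$ to $\pm b$. It therefore acts on the diagram (\ref{roof}). On $\Tw(C(M))\simeq\cC_p$ it induces the twist by $\gamma^{-1}$, and on $\Tw(B)$ it induces the twist by a graded automorphism of $A$. Consequently the action of $\gamma$ on $\widehat Z_p=\prod_jZ(A)_j$ preserves each $Z(A)_j$. The group $(B^0)^\times$ acts trivially on $Z(A)$. So by (\ref{commute}) the group $\SU_2$, and hence $\SL_2$, preserves the $u$-weights in $Z(A)$, while $\sigma$ reverses them.

\begin{prop}
The circle $g_\zeta$ acts trivially on $Z(A)$.
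\end{prop}
\begin{proof}
Let $\rho$ be the maximum of $m/j$, taken over the nonzero elements of $Z(A)_j$ of $u$-weight $m$ with $j>0$. It exists because $Z(A)$ is finitely generated. If the action is nontrivial then $\rho>0$, since $\sigma$ reverses weights.

The elements with $m<\rho j$ span an $\SL_2$-stable ideal $I$. The quotient $Z(A)/I$ is isomorphic to the subalgebra spanned by the elements with $m=\rho j$, so it is a graded domain different from $\C$. By Borel's theorem, $\exp(\C\partial)$ fixes a point of $\operatorname{Proj}Z(A)/I$. Let $\mathfrak q\supset I$ be the corresponding homogeneous prime of $Z(A)$. The graded pieces of $Z(A)/\mathfrak q$ have dimension at most one, so $\partial$ acts on them by zero.

The kernel of the map from $Z_c$ to the completion of $Z(A)/\mathfrak q$ is thus a prime ideal containing $\partial Z_c$. By Proposition \ref{equilibria} and the Nullstellensatz, it contains $\sigma(h)-h$ for all $h\in Z_c$. By continuity, $\sigma(h)-h\in\mathfrak q$ for all $h\in Z(A)$. Now choose $h\notin\mathfrak q$ of degree $j>0$ and $u$-weight $\rho j$. Then $\sigma(h)$ has $u$-weight $-\rho j$, so it lies in $I\subset\mathfrak q$. This is a contradiction.
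\end{proof}

\subsection{End of the proof}
The projective module $\widehat H_pe$ has the local endomorphism ring $\widehat Z_p$, so it corresponds to $\widehat A1_{E_0}$ for some $E_0\in F_p$. By \ref{sra} and Morita invariance,
\[\widehat A=\End_{\widehat Z_p}(\widehat A1_{E_0}).\]
Each $\widehat Z_p$-module $1_E\widehat A1_{E_0}$ therefore has a local endomorphism ring. By Proposition \ref{centre} the projections to its $u$-weight spaces are $\widehat Z_p$-linear, so it has a single $u$-weight. Hence there are integers $m_E$ such that the modified action
\[g_\zeta'=g_\zeta\sum_{E\in F_p}\zeta^{m_E}1_E\]
is trivial on $A1_{E_0}$. This module is faithful, so $g'_\zeta$ is trivial on $A$ and on $B^1$.

The line $\cH_E^0$ comes from the lowest piece of $L(E)$. By Lemma \ref{verma}, $g_\zeta'$ acts on all of $\cH_E$ by $\zeta^{m_E}$. It remains to show that $m_E$ does not depend on $E$.

By (\ref{commute}), $g'_\zeta$ acts on the highest piece of $L(E)$ as it does on the lowest. The tensor product of the highest piece with $\Lambda^n\h$ lies in $\cH(L(E))$ and has type $E\otimes\sgn$. Hence $m_{E\otimes\sgn}=m_E$.

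By (\ref{commute}) again, $T_\sigma g_\zeta'T_\sigma^{-1}=(g_\zeta')^{-1}t_\zeta$ with $t_\zeta\in(B^0)^\times$. The element $t_\zeta$ commutes with $B^1$ and the quiver is connected, so $t_\zeta$ is a scalar. As $T_\sigma$ maps the lowest piece of $L(E)$ to that of $L(E\otimes\sgn)$, we get
\[t_\zeta=\zeta^{m_E+m_{E\otimes\sgn}}=\zeta^{2m_E}.\]
So $m_E$ is constant, and Theorem \ref{purity} is proved.\qed

\section{Characters of simple modules}

\subsection{The recursion}\label{forward}
We begin with the character formula.

\begin{prop}
Let $p$ be fixed by $\SL_2$. Then $F_p\subset\cF_c(W)$, and $\ch L(E)=\chi_E(z,u)$ for all $E\in F_p$.
\end{prop}
\begin{proof}
We have $\Omega_E=0$, and by Theorem \ref{purity} we have $P_{E,E'}\in\delta_{E,E'}+zv\Z[z,v]$. By Proposition \ref{triangular}, $\ch L(E)\lambda(zu)-E$ involves only positive basis elements, and $\ch L(E)\lambda(z/u)-E$ only negative ones. Take the coefficient of $z^k$, apply $[\ ]_{\leq0}$ to the first expression and $[\ ]_{>0}$ to the second, and add. This gives (\ref{rec}). We have just seen (F2), and (F1) and (F3) hold for the set $F_p$ by \ref{coxeter}.
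\end{proof}

\subsection{Recognising the fixed points}\label{backward}
We next show that the recursion produces nothing else.

\begin{prop}
If $E\in\cF_c(W)$, then the central character $p$ of $L(E)$ is fixed by $\SL_2$.
\end{prop}
\begin{proof}
The algebra $B$ and the modules $\cH_{E'}$ have three gradings. They are given by the torus of $\SL_2$ (for which $\epsilon_i$ has degree one), the $u$-weight and the cohomological degree, and we record them by $z,u,v$. We grade $A$ dually. The torus acts on (\ref{roof}), so (\ref{equiv}) respects $z$-gradings.

Let $\nabla$ be the graded coinduced module $\Hom^{\mathrm{gr}}_{\C[x]\rtimes W}(H_c,E)$, where the $x_i$ act on $E$ by zero. It has $H^*(y;\nabla)=E$, in degree zero. It is killed by $\C[x]^W_+$ and the $y_i$ are locally nilpotent on it. So it is a union of finite-dimensional modules, with socle $L(E)$. By Frobenius reciprocity, it is the largest $z$-graded submodule of the injective hull of $L(E)$ whose composition factors other than the socle all start in positive degree. This description is invariant under the other two gradings. Hence $\nabla$ corresponds to a triply graded $A$-module $U$ with socle in degree zero. Let $G_{E'}(z,u,v)$ be the character of $1_{E'}U$. Euler characteristics in Lemma \ref{verma} give
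\[\sum_{E'\in F_p}G_{E'}P_{E',E''}=\delta_{E,E''}\quad\text{in }\Z[u^{\pm1},v^{\pm1}][[z]].\]

\emph{Step 1: $G_E$ contains only finitely many monomials $z^ku^mv^j$ with $|m|\geq j$.}
Put $\Phi=\sum_{E'}G_{E'}(z,u,u)\ch L(E')$. By Proposition \ref{triangular}, the part of $\Phi\lambda(zu)$ with $\Omega\leq0$ is $E$, and the part of $\Phi\lambda(z/u)$ with $\Omega>0$ is zero. These two conditions determine a power series in $z$ uniquely.

Let $\widetilde P$ be the matrix indexed by $\cF_c(W)$ whose $(E',E'')$ entry is the coefficient of $E''$ in $\chi_{E'}\lambda(zu)$. By (F1) it is congruent to the identity modulo $zu\Z[z,u]$. By (F2) and (F3), the series $\sum_{E'}(\widetilde P^{-1})_{E,E'}\chi_{E'}$ satisfies the same two conditions, so it equals $\Phi$. Therefore $\Phi$ has only finitely many terms with nonpositive exponent of $u$. There is no cancellation in the definition of $\Phi$, so $G_E$ has only finitely many monomials with $m+j\leq0$. The same argument with $v=u^{-1}$ and the two signs exchanged treats the monomials with $m-j\geq0$.

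\emph{Step 2: if $p$ is not fixed by $\SL_2$, there are infinitely many such monomials.}
A point of an affine variety fixed by a Borel subgroup is fixed by $\SL_2$. So $\partial'h$ is a unit for some $h\in\widehat Z_p$. A derivation maps the square of the radical of $\widehat H_p$ into the radical. We may therefore take $h\in Z(A)_1$, homogeneous for all three gradings. Its $z$-degree is $-2$. By Lemma \ref{second}, the $z$-degree and the $u$-weight have opposite parities on $C^1(M)$. So $h$ has odd $u$-weight.

The operator $D\varphi=-\varphi\circ\partial'$ on $\nabla$ implements $\partial'$, so $[D,h^j]=jh^{j-1}\partial'h$. By induction, no power $h^j$ kills $\nabla$. The image of $h^j$ then contains the socle. This gives a homogeneous vector in $1_EU$ of $v$-degree $j$ whose $u$-weight is an odd multiple of $j$, for every $j\geq1$. This contradicts Step 1.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
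Part (a) is the combination of Propositions \ref{forward} and \ref{backward}. By (a) and \ref{parabolic}(ii), every simple module has a character of the form stated in (b). Conversely, let $E\in\cF_c(W')$ and let $\xi$ have stabiliser $W'$. Extend $L_c(E)$ to $H_c(W',\h)$ by letting $x''$ act through $\xi$ and $y''$ by zero. By \ref{parabolic}(i) this gives a simple $H_c$-module with character $\Ind_{W'}^W\chi_E(1,1)$.\qed

\begin{cor}
For $E,E'\in\cF_c(W)$ let $P_{E,E'}(z,u)$ be the coefficient of $E'$ in $\chi_E\lambda(zu)$. Then
\[P_{E,E'}(1,u)=\sum_i(-u)^i\dim\Ext^i_{H_c}(\Delta(E'),L(E)).\]
The graded multiplicity of $L(E)$ in $\overline\Delta(E')$ is the $(E',E)$ entry of $\prod_i(1-z^{d_i})\,P(z,1)^{-1}$, where the $d_i$ are the degrees of $W$.
\end{cor}
\begin{proof}
The first claim follows from (\ref{ext}), Proposition \ref{triangular} and Theorem \ref{purity}. For the second, note that $\chi_E(z,1)\lambda(z)=\sum_{E'}P_{E,E'}(z,1)E'$, and that $\overline\Delta(E')$ has graded character $\prod_i(1-z^{d_i})\,E'/\lambda(z)$.
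\end{proof}

\subsection{Complex parameters}\label{complex}
Now let $c$ be any complex parameter.

\begin{prop}
For all but finitely many $\beta$ on the unit circle, the real parameter $c'=\operatorname{Re}(\beta c)$ has the following properties. The modules $L_c(E)$ and $L_{c'}(E)$ have the same graded character for all $E$, and the simple modules of $H_c$ and $H_{c'}$ afford the same set of $W$-characters.
\end{prop}
\begin{proof}
Rescaling the $x_i$ gives $H_c\cong H_{\beta c}$. Simple modules have dimension at most $|W|$, \cite{EG}. After replacing $c$ by $\beta c$, with $\beta$ outside a finite set, we may assume that the trace of $\Omega$ on a $W$-module of dimension at most $|W|$ vanishes whenever its real part does.

Give $L_c(E)$ a harmonic metric. Its graded pieces are orthogonal, as in \ref{second}. Put $\tilde a=(a+ib)/\sqrt2$, with adjoint element $\tilde b=(b+ia)/\sqrt2$. By Proposition \ref{flat}, $\tilde a^2=\frac12(\kappa+\kappa^\dagger)$, so $\tilde a$ defines a graded $H_{c'}$-module. By (\ref{mu}), its operator $\mu$ is $-2\sum_s\operatorname{Im}(c_s)s$.

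On any submodule, $\sum_s\operatorname{Re}(c_s)s$ is a sum of commutators and has trace zero. By our assumption $\mu$ also has trace zero there. By (\ref{sub}) the submodule is stable under $\tilde b$, hence under $a$. So the new module is simple, and it is $L_{c'}(E)$. The second claim follows by applying the first to all parabolic subgroups and using \ref{parabolic}.
\end{proof}

\subsection{Examples}
Let $c=1$. For $W=S_3$ and $E=\h$, the recursion gives
\[\chi_E=\h+z(u^{-1}\mathrm{triv}+u\,\sgn)+z^2\h.\]
The same formula holds for the dihedral group of order $10$, whose other two-dimensional representation $E'$ has $\chi_{E'}=E'$.

Let $W=H_3=A_5\times\{\pm1\}$. Denote the irreducible representations of $A_5$ by $\mathbf1,\mathbf3,\mathbf3',\mathbf4,\mathbf5$, where $\h$ restricts to $\mathbf3$. Let $E$ be $\mathbf4$ with $-1$ acting trivially. Then $-1$ acts on $\chi_k$ by $(-1)^k$, and (\ref{rec}) gives
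\begin{align*}
\chi_0=\chi_6&=\mathbf4,&\chi_1=\chi_5&=u^{-1}\mathbf3'+u\,\mathbf5,\\
\chi_2=\chi_4&=u^2\,\mathbf3+\mathbf4+\mathbf5,&\chi_3&=u^3\,\mathbf1+u\,\mathbf3+u^{-1}\mathbf3'+u\,\mathbf5,
\end{align*}
with $\chi_k=0$ for $k>6$. The coefficient of $\mathbf4$ in $\chi_E\lambda(zv)$, for $v=u^{\pm1}$, is $(1-vz)(1-vz^3)(1-vz^5)$. The computation for $E\otimes\sgn$ is the same with $u$ inverted. So $\cF_c(W)=\{E,E\otimes\sgn\}$, and both simple modules have dimension $60$. Together with the rank two computations, Theorem \ref{main}(b) shows that the dimensions of the simple modules for $H_3$ are $24$, $60$, $72$ and $120$.

\begin{thebibliography}{DGMS}

\bibitem[AMM]{AMM} H. Airault, H. McKean and J. Moser, \emph{Rational and elliptic solutions of the Korteweg--de Vries equation and a related many-body problem}, Comm. Pure Appl. Math. 30 (1977).

\bibitem[B]{B} G. Bellamy, \emph{Cuspidal representations of rational Cherednik algebras at $t=0$}, Math. Z. 269 (2011).

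\bibitem[BT]{BT} G. Bellamy and U. Thiel, \emph{Cuspidal Calogero--Moser and Lusztig families for Coxeter groups}, arXiv:1505.00486.

\bibitem[BE]{BE} R. Bezrukavnikov and P. Etingof, \emph{Parabolic induction and restriction functors for rational Cherednik algebras}, Selecta Math. 14 (2009).

\bibitem[BM]{BM} R. Bezrukavnikov and I. Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. 178 (2013).

\bibitem[BR]{BR} C. Bonnaf\'e and R. Rouquier, \emph{Cherednik algebras and Calogero--Moser cells}, arXiv:1708.09764.

\bibitem[C1]{C1} D. Ciubotaru, \emph{Dirac cohomology for symplectic reflection algebras}, Selecta Math. 22 (2016).

\bibitem[C2]{C2} D. Ciubotaru, \emph{One-$W$-type modules for rational Cherednik algebra and cuspidal two-sided cells}, Bull. Inst. Math. Acad. Sin. 13 (2018).

\bibitem[DGMS]{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975).

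\bibitem[DG]{DG} J. J. Duistermaat and F. A. Gr\"unbaum, \emph{Differential equations in the spectral parameter}, Comm. Math. Phys. 103 (1986).

\bibitem[EG]{EG} P. Etingof and V. Ginzburg, \emph{Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. 147 (2002).

\bibitem[G1]{G1} I. Gordon, \emph{Baby Verma modules for rational Cherednik algebras}, Bull. London Math. Soc. 35 (2003).

\bibitem[G2]{G2} I. Gordon, \emph{Quiver varieties, category $\mathcal O$ for rational Cherednik algebras, and Hecke algebras}, Int. Math. Res. Pap. (2008).

\bibitem[H]{H} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).

\bibitem[K]{K} A. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994).

\bibitem[M]{M} M. Martino, \emph{Blocks of restricted rational Cherednik algebras for $G(m,d,n)$}, arXiv preprint (2010).

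\bibitem[S]{S} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[T1]{T1} U. Thiel, \emph{CHAMP: a Cherednik algebra Magma package}, arXiv:1403.6686.

\bibitem[T2]{T2} U. Thiel, \emph{Restricted rational Cherednik algebras}, arXiv:1603.05230.

\bibitem[V]{V} M. Verbitsky, \emph{Hyperholomorphic bundles over a hyperk\"ahler manifold}, J. Algebraic Geom. 5 (1996).

\bibitem[XZG]{XZG} C. Xu, Z. Zhuang and H. Guenancia, \emph{Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, arXiv:2606.02401.

\end{thebibliography}

\end{document}
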